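\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Aa}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}
\newcommand{\Ah}{\mathcal{A}}\newcommand{\Dh}{\mathcal{D}}\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Nh}{\mathcal{N}}\newcommand{\Hh}{\mathcal{H}}\newcommand{\Sh}{\mathcal{S}}
\newcommand{\MM}{\mathcal{MM}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\Ab}{\overline{\mathcal{A}}}\newcommand{\om}{\underline{\omega}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\CH}{\operatorname{CH}}\newcommand{\pr}{\operatorname{pr}}
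\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pt}[1]{\par\bigskip\noindent{\bf #1}\ }
\newcommand{\ende}{\hspace*{\fill} q.e.d.}
\begin{document}

\begin{center}
{\Large\sc Extensions of Mixed Motives\\[2mm] and the Value $L(\Sym^2E,3)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

Beilinson's conjecture, in the form given to it by Deligne and Scholl (\cite{Be}, \cite{Sc}), expresses a non-critical value $L(M,n)$ of a pure motive $M$ as a determinant of periods of one-extensions of $\Q(0)$ by $M(n)$. To prove such a formula, one has to produce extensions of geometric origin, and one has to connect them with the $L$-function.

For an elliptic curve $E$, and $M=\Sym^{k-2}h^1(E)$, $n=k-1$, the first task is the subject of the {\it elliptic Zagier conjecture} \cite{W1}. Its step $k=2$ is treated in \cite{W2}. For $k=3$, the link with $L(E,2)$ is provided by Beilinson's theorem on modular curves (see \cite{GL}), and for curves with complex multiplication there is Deninger's theorem \cite{De}. For $k=4$ and $E$ without complex multiplication, the regulator is a $2\times2$ determinant. Mestre and Schappacher \cite{MS} compared it numerically with $L(\Sym^2E,3)$, but to our knowledge, no relation has been proved for any such curve. The Rankin--Selberg method of \cite{Be} reaches only the point $s=2$, where the regulator has rank one. A different case of rank two is studied in \cite{ABH}.

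This article establishes the link at $s=3$. Denote by $\MM$ Nori's category of mixed motives over $\Q$. For every $E/\Q$ without complex multiplication, we construct an element
\[
\Xi\in\textstyle\bigwedge^2_\Q\Ext^1_{\MM}(\Q(0),\Sym^2h^1(E)(3))
\]
whose regulator determinant is $\pi^{-4}L(\Sym^2E,3)$, as the conjecture predicts. We do the same for $L(E_1\times E_2,3)$, for any two curves over $\Q$ which are not geometrically isogenous. In particular, the real regulator has full rank, and these $L$-values are periods. The precise statement is Theorem 1.3.

The theorem concerns the existence half of the conjecture. We give no upper bound for $\Ext^1$, and we do not show that our extensions come from $K$-theory or from the elliptic polylogarithm. Their integrality is obtained only at the primes where one of the curves has potentially good reduction.

There are three steps.

1. We embed a product $X$ of modular curves into a cube of larger orthogonal Shimura varieties, by adding definite lattices whose theta series have no common zero on a Siegel variety $\Ab$ of genus three. The Koszul complex of these theta series converts a class in $H^3(\Ab,\om^2(-D))$ into a relation among special cycles on the cube. The relation defines a one-extension.

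2. We compute its regulator by means of a one-parameter family of Thom forms. The result is the Serre pairing of the given class with a theta lift from $\Or(2,2)$ to $\Sp_6$.

3. Since $\Ab$ has dimension six and canonical weight four, $H^3(\Ab,\om^2(-D))$ carries a {\it rational alternating form}. This form produces $\Xi$. It identifies the determinant with the Petersson product of two theta lifts, which we evaluate by the Rallis inner product formula.

Adding definite lattices is Borcherds' embedding trick \cite{Bo}; Howard and Madapusi \cite{HM} vary the lattice in order to remove poles. Step 1 extends this to higher cohomology. The description of the Kudla--Millson form as a Thom form is due to Garc\'{\i}a \cite{Ga} and Branchereau \cite{Br}, and transgressions of Thom forms are central in \cite{BCG}. That rational structures on the cohomology of arithmetic quotients should detect regulators is the idea behind Borel's theorem on $\zeta_F(n)$, Harder's construction of mixed motives \cite{Ha}, and the conjectures of \cite{PV}.

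Section 1 states the result. Section 2, which is independent of the others, constructs the Thom forms. Sections 3 and 4 carry out steps 1 and 2. Sections 5 and 6 contain the automorphic computation, and section 7 completes the proof.

\medskip
{\bf Notation:} $\Hh_g$ is the Siegel half space of genus $g$, and $\tau=R+iY\in\Hh_3$. We write $a\approx b$ if $a=cb$ for a constant $c\in\Q(i)^\ast$, and $[G]:=G(\Q)\backslash G(\Aa)$.

\section{One-extensions and regulators}

\pt{1.1} We take $\MM$ with rational coefficients, and use the following facts (\cite{HMS}, chapters 9 and 10). The category is abelian. It has faithful exact realizations in Hodge--de Rham structures and in $l$-adic Galois representations. There is a contravariant triangulated tensor functor $R\Gamma$ from Voevodsky's geometric motives over $\Q$ to $D^b(\MM)$. On a bounded complex of varieties, it computes the cohomology with its usual mixed Hodge structure.

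Thus a cycle over $\Q$ of codimension $r$ gives a morphism $\Q(-r)\to H^{2r}$, and $a\in\Q^\ast\otimes\Q$ gives a {\it Kummer extension} of $\Q(0)$ by $\Q(1)$ (compare \cite{W2}, 2.2). The underlying real Hodge structure is classified by $\log|a|$. Hence {\it a Kummer extension over $\Q$ is trivial as soon as its real Hodge structure is split.}

\pt{1.2} Let $E_1,E_2$ be elliptic curves over $\Q$. We consider two cases:

(S) $E_1=E_2=E$ has no complex multiplication over $\overline\Q$, and $M:=\Sym^2h^1(E)$.

(R) $E_1$ and $E_2$ are not isogenous over $\overline\Q$, and $M:=h^1(E_1)\otimes h^1(E_2)$.

\noindent Let $d\in\{3,4\}$ be the rank of $M$. In both cases, $M_B$ contains no non-zero Hodge class. Choose a basis $e_j^\pm$ of $H^1(E_j(\C),\Q)$ on which complex conjugation acts by $\pm1$. The invariant part $M_B^+$ has the basis $e^\pm:=e_1^\pm\otimes e_2^\pm$. Put
\[
\mathbf e:=(2\pi i)^2e^+\wedge(2\pi i)^2e^-\in\textstyle\bigwedge^2M_B(2)^+ .
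\]
In an extension of $\Q(0)$ by $M(3)$, the element $1$ has a unique lift $e_F$ to $F^0$. The {\it regulator} is
\[
r:\Ext^1_{\MM}(\Q(0),M(3))\longrightarrow M_B(2)^+\otimes\R,\qquad \xi\longmapsto\tfrac12(e_F-\overline{e_F}).
\]

\pt{1.3} {\bf Theorem:} In cases (S) and (R), there are finitely many $\xi_j,\xi'_j\in\Ext^1_{\MM}(\Q(0),M(3))$ such that
\[
\sum_j r(\xi_j)\wedge r(\xi_j')=\pi^{2-2d}\,L(M,3)\cdot\mathbf e .
\]

{\bf Remark:} The gamma factor of $M$ is $\Gamma_\C(s)\Gamma_\R(s)$, resp.\ $\Gamma_\C(s)\Gamma_\C(s-1)$, and its conductor is a square. By the functional equation, $\pi^{2-2d}L(M,3)$ is a rational multiple of the leading coefficient $L''(M,0)$.

\pt{1.4} {\bf Corollary:} a) The image of $r$ spans $M_B(2)^+\otimes\R$.

b) $L(M,3)$ lies in the Kontsevich--Zagier ring of periods, with $\pi$ inverted.

c) If the image of $r$ has $\Q$-dimension two, then its determinant is $\Q\cdot L''(M,0)\,\mathbf e$.

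d) If $p$ does not divide the denominators of both $j(E_1)$ and $j(E_2)$, then the $l$-adic realizations of the $\xi_j,\xi'_j$ split over $\Q_p$ for all $l\ne p$.

{\bf Proof:} $L(M,3)\neq0$ since the Euler product converges absolutely. This gives a) and c). The coordinates of $r(\xi)$ are imaginary parts of periods of $\xi$, up to powers of $\pi$; this gives b). In d), neither $M_l(3)$ nor its Tate dual $M_l$ has a Frobenius eigenvalue of weight $0$ at $p$. So $H^1(\Q_p,M_l(3))=0$ by local duality and the Euler characteristic formula. \ende

\section{A family of Thom forms}

\pt{2.1} Let $V$ be a real quadratic space of signature $(m,2)$, with $(x,x)=2Q(x)$. Let $\Dh$ be the space of oriented negative planes. Its complex structure is obtained by sending a plane with oriented orthonormal basis $e_1,e_2$ to the isotropic line $\C(e_1+ie_2)$. Denote by $\Nh$ the tautological plane bundle, with the metric $-(\,,)$, its natural connection, and the rotation $J:e_1\mapsto e_2$.

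On $\Dh\times\Hh_3\times[-1,1]$, with coordinate $t$ on the last factor, equip $\Nh^3$ with the metric $|v|^2=-\sum Y_{ij}(v_i,v_j)$ and the connection
\[
\nabla:=\nabla_\Nh+A,\qquad A:=\tfrac12Y^{-1}(dY-tJ\,dR).
\]
It is metric because $J\,dR$ is skew. Let $\Omega$ be its curvature. By orthogonal projection, $x\in V^3$ defines a section $v$ of $\Nh^3$. The pullback under $v$ of the Thom form of Mathai and Quillen \cite{MQ} is the $6$-form
\[
U_x=\frac18\int^B\exp\Big(-2\pi|v|^2+2\,{}^t\chi\nabla v-\frac1{2\pi}\,{}^t\chi\,\Omega\,\chi\Big).
\]
Here we use an oriented orthonormal frame, $\chi$ is a column of six variables anticommuting with each other and with $1$-forms, and $\int^B$ takes the coefficient of their suitably ordered product. The exponent is killed by $\nabla+2\pi\sum v_a\,\partial/\partial\chi_a$, so $U_x$ is closed.

From now on, we reduce forms modulo the ideal generated by the $d\tau_{ij}$. Thus $dR=-i\,dY$ and $dY=\frac i2d\overline\tau$, and the differential along $\Hh_3$ becomes $\overline\partial$.

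{\bf Definition:} $\Phi_x:=\exp\big(\pi i\operatorname{tr}((x,x)\tau)\big)\cdot U_x$.

\pt{2.2} Fix $z_0\in\Dh$ and an adapted orthonormal basis of $V$. Then $x\in V^3$ has positive coordinates $u_1,\dots,u_m\in\R^3$ and negative coordinates $v_1,v_2\in\R^3$. Put $G_0:=\exp(-\pi(|u|^2+|v|^2))$. For each scalar coordinate $y$, let $\hat y:=y-\frac1{2\pi}\partial/\partial y$. These operators commute.

At $z_0$ we have $\nabla_\Nh v=-\varpi u$, with a $2\times m$ matrix $\varpi$ of $1$-forms. For any quantity with values in the negative plane, write $y^\pm:=y_1\pm iy_2$. The row $\varpi^+$ is a basis of the $(1,0)$-forms on $\Dh$, and $\varpi^-$ is its conjugate.

{\bf Lemma:} At $z=z_0$ and $\tau=i$, we have $\Phi=\frac18\int^B\exp(S)\,G_0$, where
\begin{align*}
S={}&-\tfrac12\big(\chi^-\!\cdot\varpi^+\hat u+\chi^+\!\cdot\varpi^-\hat u\big)
+\tfrac{1-t}4\,\chi^-\!\cdot dY\hat v^+ +\tfrac{1+t}4\,\chi^+\!\cdot dY\hat v^-\\
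&+\tfrac1{4\pi}\,\chi^-\!\cdot(dt\wedge dY)\chi^+ .
\end{align*}

{\bf Proof:} We have $\nabla v=Cx$ with $C=(-\varpi,A)$. The curvature of $\Nh$ is $-\varpi\wedge{}^t\varpi$. At $\tau=i$ and for fixed $t$, one has $dA=-dY\wedge A$ and $dY=A+{}^tA$, so $dA+A\wedge A=-{}^tA\wedge A$. Modulo $d\tau$,
\[
A=\tfrac12dY(1+itJ),\qquad{}^tA=\tfrac12dY(1-itJ),
\]
and hence ${}^tA\wedge A=A\wedge{}^tA$. Therefore
\[
\Omega=-C\wedge{}^tC+\tfrac i2\,dt\wedge dY\,J .
\]
Put $a:={}^t\chi\,C$, so that $a\cdot a=-{}^t\chi\,C\wedge{}^tC\,\chi$. Now apply the generating identity for Hermite functions,
\[
\exp(a\cdot\hat x)\,G_0=\exp\big(2a\cdot x-\tfrac1{2\pi}a\cdot a\big)\,G_0,
\]
and pass to the coordinates $y^\pm$, on which $J$ acts by $\pm i$. \ende

\pt{2.3} {\bf Proposition:} a) $\Phi_x$ is closed, and $\Phi$ is $\Or(V)$-equivariant.

b) Let $L$ be positive definite, $x\in V^3$, $y\in L^3$. The form $\Phi_{x+y}$ for $V\oplus L$ restricts on $\Dh$ to $\exp(\pi i\operatorname{tr}((y,y)\tau))\,\Phi_x$.

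c) Along $\Dh$, the restriction of $\Phi$ to $t=1$ has holomorphic degree $3$, and the restriction to $t=-1$ has antiholomorphic degree $3$.

d) $\int_{-1}^1\Phi$ is invariant under reversal of the orientation of the planes.

e) For fixed $(\tau,t)$, the restriction of $\Phi$ to $\Dh$ is the Kudla--Millson form.

f) $\Phi$ has weight $k=1+m/2$ under the Weil representation $\omega$. That is, for $m$ even and $g\in\Sp_6(\R)$, the value of $g^\ast\Phi$ at $\tau=i$ is $\det j(g,i)^k\,\omega(g)(\Phi|_{\tau=i})$, where $j(g,\tau)$ is the usual automorphy factor.

{\bf Proof:} a) and b) are clear from the definition. At $t=\pm1$, the three variables $\chi^\mp$ occur in $S$ only together with $\varpi^\pm$. This gives c). Reversal replaces $J$ by $-J$, hence $t$ by $-t$, and it changes the orientation of $\Nh^3$. The two resulting signs cancel, which gives d). Setting $dY=dt=0$ in 2.2 yields the defining formula of \cite{KM}, normalized as a Thom form (see \cite{Br}). This is e).

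For $g$ in the Siegel parabolic, f) follows from the naturality of the metric and the connection. It remains to treat the stabilizer of $i$, where $j=j(g,i)$ is unitary. Such a $g$ pulls back $dY$ to $j\,dY\,{}^tj$. In the Fock model, $\omega(g)$ multiplies $G_0$ by $\det j^{\,1-m/2}$, and substitutes $j^{-1}\hat u$ for $\hat u$ and ${}^tj\,\hat v$ for $\hat v$. By inspection,
\[
S(\chi;\ \hat u,\ \hat v,\ j\,dY\,{}^tj)=S({}^tj\chi;\ j^{-1}\hat u,\ {}^tj\,\hat v,\ dY).
\]
The substitution in $\chi^+$ and $\chi^-$ multiplies $\int^B$ by $\det j^2$. Since $k+1-m/2=2$, the claim follows. \ende

\section{A cube of Shimura varieties}

\pt{3.1} From now on, $V:=M_2(\Q)$ with $Q=\det$. Its signature is $(2,2)$. Let $N$ be the product of the conductors of $E_1$ and $E_2$. Fix a $\Q$-valued Schwartz function $\phi$ on $V(\Aa_f)^3$. For a suitable multiple $N'$ of $N$ and $\Lambda:=N'M_2(\Z)$, it is a function on $(\Lambda^\vee/\Lambda)^3$. Choose $\ell\ge3$ such that the principal congruence subgroup of level $\ell$ in $\Sp_6(\hat\Z)$ fixes $\phi$.

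Let $\Ah/\Q$ be the Siegel variety with level structure of type $\mu_\ell^3\times(\Z/\ell)^3$, so that $\Ah(\C)=\Gamma(\ell)\backslash\Hh_3$. Let $\Ab$ be a smooth projective toroidal compactification over $\Q$, with boundary $D$, Hodge line bundle $\om$, and canonical bundle $K$. By \cite{FC}, $\mathcal M_k:=H^0(\Ab,\om^k)$ is the space of modular forms with rational Fourier coefficients. Moreover, multiplication by $(2\pi i)^6d\tau$, where $d\tau:=\bigwedge_{i\le j}d\tau_{ij}$, is an isomorphism $\om^4(-D)\cong K$ over $\Q$. We put
\[
\int_\Ah:=(2\pi i)^{-6}\int_{\Ah(\C)} .
\]
Up to sign, this is the trace map of Serre duality over $\Q$.

Choose $k_0\ge12$, divisible by $4$, such that the forms of level one and weight $k_0$ have no common zero on the Satake compactification. By \cite{Boe}, they are spanned by the theta series $\vartheta_1,\dots,\vartheta_n$ of the positive definite even unimodular lattices $L_1,\dots,L_n$ of rank $2k_0$. So {\it the $\vartheta_i\in\mathcal M_{k_0}$ have no common zero on $\Ab$.}

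\pt{3.2} For $I\subset\{1,\dots,n\}$, put
\[
\Lambda_I:=\Lambda\oplus\bigoplus_{i\in I}L_i,\qquad V_I:=\Lambda_I\otimes\Q,\qquad k_I:=2+k_0|I| .
\]
Let $X_I/\Q$ be the Shimura variety for $\GSpin(V_I)$ whose level is the largest compact subgroup preserving $\Lambda_I$ and acting trivially on $\Lambda_I^\vee/\Lambda_I=\Lambda^\vee/\Lambda$. It is the quotient of a smooth variety by a finite group. Its rational Chow groups and its complex $A^\cdot(X_I)$ of $C^\infty$-forms are those of the corresponding orbifold. The variety $X:=X_\emptyset$ is an affine surface.

The maps $X_I\to X_{I\cup\{i\}}$, with the Koszul signs, define a complex of varieties
\[
C:\quad C_0\to C_1\to C_2\to C_3\to C_4,\qquad C_j:=\coprod_{|I|=j}X_I .
\]
We denote by $\delta$ the induced alternating sum of restriction maps, from $C_{j}$ to $C_{j-1}$.

\pt{3.3} Consider $\phi$ as a function on $(\Lambda_I^\vee/\Lambda_I)^3$, and put
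\[
\Theta_I:=\sum_{x\in V_I^3}\phi(h^{-1}x)\,\Phi_x,\qquad h\in\GSpin(V_I)(\Aa_f).
\]
By 2.3, this is a closed $6$-form on $X_I(\C)\times\Ah(\C)\times[-1,1]$ with values in $\om^{k_I}$. Like any theta kernel, it has moderate growth, together with its derivatives. The restriction of $\Theta_{I\cup\{i\}}$ to $X_I$ is $\vartheta_i\Theta_I$. By 2.3~c), $\Theta_\emptyset$ restricts to zero at $t=\pm1$.

For $I\ne\emptyset$, let $Z_I=\sum_TZ_I(T,\phi)q^T$ be Kudla's generating series of special cycles of codimension three. We use three known results:

(i) $Z_I\in\mathcal M_{k_I}\otimes_\Q\CH^3(X_I)$ (\cite{BR}; see \cite{HM}, Theorem A).

(ii) The restriction of $Z_{I\cup\{i\}}$ to $X_I$ is $\vartheta_iZ_I$ (\cite{HM}, Theorem E).

(iii) For fixed $(\tau,t)$, the class of $\Theta_I$ in $H^6(X_I(\C),\C)$ is the topological cycle class of $Z_I(\tau)$ (\cite{KM}).

\pt{3.4} {\bf Proposition:} Let $I\neq\emptyset$.

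a) $H^3(X_I)=H^5(X_I)=0$. In $\MM$, the objects $H^2(X_I)$ and $H^4(X_I)$ are direct sums of copies of $\Q(-1)$ and $\Q(-2)$ respectively.

b) $H_4(X_I(\C),\Q)$ is spanned by images of smooth projective surfaces over $\Q$.

c) $H^q(F^3A^\cdot(X_I))$ vanishes for $q\le5$, and injects into $H^6(X_I(\C),\C)$ for $q=6$. Here $F^3$ denotes the forms of holomorphic degree $\ge3$, without growth conditions.

{\bf Proof:} Let $U\subset V_I$ be positive definite of dimension $\le2$, and $i\in I$. The lattice $U^\perp\cap L_i$ is saturated of corank $\le2$ in $L_i$. So its reduction modulo any $p$ contains a hyperbolic plane, which lifts to $\Z_p$. Hence the level induced on $\GSpin(U^\perp)$ has spinor norm $\hat\Z^\ast$, and the corresponding Shimura variety over $\Q$ is geometrically connected. Thus $X_I(\C)$ is connected, and each connected special cycle of codimension $\le2$ on it is defined over $\Q$.

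Let $X'$ be a neat connected Galois congruence cover of $X_I(\C)$. Its dimension $m$ is at least $26$. For $q<m/2$, the group $H^q(X',\Q)$ vanishes if $q$ is odd, by the theorems of Zucker and Vogan--Zuckerman. It is spanned by special cycles if $q$ is even. For both statements, see \cite{BLMM}. Pushing forward to $X_I$ gives a).

The Baily--Borel boundary of $X'$ has dimension $\le1$. So a general linear section $W\subset X'$ over $\overline\Q$ of dimension five is smooth and projective. By the Lefschetz theorem for quasi-projective varieties, $H^4(X')\cong H^4(W)$. This group is spanned by algebraic classes. By hard Lefschetz, so is $H_4(W)\cong H^6(W)$. Hence $H_4(X_I(\C),\Q)$ is spanned by projective surfaces over $\overline\Q$. By a), Galois conjugate surfaces have the same class. Resolving singularities gives b).

By \cite{O}, Theorem 1, if an analytic subset of codimension $c$, containing the singular locus, is removed from a compact K\"ahler space, then the analytic Hodge spectral sequence of the complement degenerates in total degrees $<c-1$. Therefore $H^q(F^3A^\cdot(X'))\to H^q(X',\C)$ is injective for $q\le6$. The image is zero for $q=3,5$. For $q=4$, it injects into $F^3H^4(W)=0$. Taking invariants gives c). \ende

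\pt{3.5} Normalize $R\Gamma(C)$ so that it has the spectral sequence $E_1^{-j,q}=H^q(C_j)\Rightarrow H^{q-j}(C)$, with $d_1=\delta$. Put
\[
\bH:=H^2(C)(3)\in\MM,
\]
and let $\bH_0\subset\dots\subset\bH_4=\bH$ be the resulting filtration. Proposition 3.4~a) has the following consequences.

First, $\bH_0$ is the quotient of $H^2(X)(3)$ by a mixed Tate motive.

Second, $\bH_1=\bH_0$ and $\bH_3=\bH_2$, and $\T:=\bH_2/\bH_0$ is a direct sum of copies of $\Q(1)$.

Third, let $\kappa\in\CH^3(C_4)$ satisfy $\delta\kappa=0$. Its class is killed by $d_2$ since $H^5(C_2)=0$, by $d_3$ for reasons of weight, and by $d_4$ since $X$ is affine. So it defines a morphism $\Q(0)\to\bH/\bH_2$. Pullback gives an extension
\[
0\longrightarrow\bH_2\longrightarrow\bH_\kappa\longrightarrow\Q(0)\longrightarrow0 .
\]

\pt{3.6} {\bf Lemma:} If the extension $\bH_\kappa/\bH_0$ of $\Q(0)$ by $\T$ splits as a real Hodge structure, then it splits in $\MM$.

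{\bf Proof:} By 1.1, it suffices to show that it is a tuple of Kummer extensions. Since $\delta\kappa=0$ holds in the Chow group, $\kappa$ lifts to a motivic cohomology class of the complex $C_3\to C_4$. Its boundary is a class $u\in H^5_{\mathcal M}(C_2,\Q(3))$. As $H^5(C_2)=0$, the cone of $R\Gamma(u)$ yields an extension of $\Q(0)$ by $H^4(C_2)(3)$.

Its pushout along the class of a surface as in 3.4~b) is the realization of the integral of $u$ over that surface. This integral lies in $H^1_{\mathcal M}(\Q,\Q(1))=\Q^\ast\otimes\Q$. So the extension is a tuple of Kummer extensions.

The same then holds for its pushout to
\[
\T':=\operatorname{coker}\big(H^4(C_3)\to H^4(C_2)\big)(3).
\]
By the long exact sequence, this pushout is the preimage of $\kappa$ in the cohomology of $C_2\to C_3\to C_4$. Hence it is also the pushout of $\bH_\kappa/\bH_0$ along the inclusion $\T\subset\T'$. That inclusion splits, both sides being sums of copies of $\Q(1)$. \ende

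\pt{3.7} The total complex of the $A^\cdot(C_j)$ computes $H^\cdot(C)\otimes\C$. A cochain of degree two is a family $c=(c_j)$ with $c_j\in A^{2+j}(C_j)$.

{\bf Lemma:} Let $c$ be a cocycle with all $c_j\in F^3$, and with $c_4$ representing the class of $\kappa$. Then $(2\pi i)^3[c]$ is the lift of $\kappa$ to $F^0\bH$.

{\bf Proof:} The lift exists by strictness, and is unique because $F^0\bH_2=0$. It can be represented by a cocycle in $F^3$. Indeed, replace each $X_I$ by the bar construction for a neat Galois cover of fixed principal level. This gives a diagram of smooth varieties with the same cohomology. Its Hodge filtration is defined by logarithmic forms, and these map to $C^\infty$-forms compatibly with $F^3$. On the other hand, by 3.4~c), a cocycle in $F^3$ is determined up to a coboundary by the class of $c_4$. \ende

\section{Extensions attached to coherent cohomology classes}

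\pt{4.1} Put $\Kh_j:=\bigoplus_{|I|=j}K\otimes\om^{-k_I}$. By 3.1, contraction $\partial_\vartheta$ with $(\vartheta_1,\dots,\vartheta_n)$ gives an exact complex of vector bundles on $\Ab$,
\[
\cdots\longrightarrow\Kh_2\longrightarrow\Kh_1\longrightarrow\Kh_0=\om^2(-D)\longrightarrow0 .
\]
Let $H:=H^3(\Ab,\Kh_0)$, a $\Q$-vector space of finite dimension. The product $\Kh_0\otimes\Kh_0\to\om^4(-D)=K$ and the trace define a form
\[
B:H\times H\longrightarrow\Q .
\]
It is alternating, because the degree is odd.

By \cite{H}, \S\,2, the $C^\infty$ Dolbeault complex of $\om^k(-D)$ on $\Ab(\C)$ is a quasi-isomorphic subcomplex of the complex of forms on $\Ah(\C)$ which decrease rapidly with all their derivatives. Such forms can be integrated against forms of moderate growth, and Stokes' formula holds. In particular, $B$ is computed by $\int_\Ah$ on rapidly decreasing representatives.

\pt{4.2} We have $\GSpin(V)=\{(g_1,g_2)\in\GL_2^2\mid\det g_1=\det g_2\}$, acting by $x\mapsto g_1xg_2^{-1}$. The isotropic vectors ${}^t(z_1,1)\cdot(1,-z_2)$ identify one component of $\Dh$ with $\Hh_1\times\Hh_1$. We get a finite morphism $X\to Y_0(N)^2$. The modular parametrizations attached to the two newforms then give
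\[
f:X\longrightarrow E_1\times E_2 .
\]
Represent $a\in M_B\otimes\C$ by an invariant form on $E_1\times E_2$. Then $f^\ast a$ is cuspidal.

Compose the trace to $Y_0(N)^2$, the K\"unneth isomorphism, the Manin--Drinfeld projectors $H^1(Y_0(N))\to H^1(X_0(N))$, and the projection to $M$. The Manin--Drinfeld projector is a polynomial in Hecke correspondences, so the result is a morphism $\pr:H^2(X)\to M$ in $\MM$. For a closed $2$-form $\rho$ of moderate growth,
\[
\langle\pr[\rho],a\rangle=\int_{X(\C)}\rho\wedge f^\ast a,
\]
where $\langle\,,\rangle$ is the intersection form on $E_1\times E_2$. Since $M_B$ has no Hodge classes, 3.5 shows that $\pr$ induces a morphism $\bH_0\to M(3)$.

{\bf Definition:} Let $\eta:=\int_{-1}^1\Theta_\emptyset$. For a closed cuspidal $2$-form $\alpha$ on $X(\C)$, put
\[
\rho(\alpha):=\int_{X(\C)}\eta\wedge\alpha .
\]
By 3.3, $\eta$ is closed. So $\rho(\alpha)$ is a $\overline\partial$-closed $(0,3)$-form on $\Ah(\C)$ with values in $\om^2$.

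\pt{4.3} {\bf Theorem:} For every $\beta\in H$, there is $\xi(\beta)\in\Ext^1_{\MM}(\Q(0),M(3))$ such that
\[
\langle r(\xi(\beta)),a\rangle=\tfrac12(2\pi i)^3\int_\Ah\beta\wedge\rho(f^\ast a)\qquad\text{for all }a\in M_B\otimes\C .
\]

{\bf Proof:} Represent $\beta$ by a $C^\infty$-form on $\Ab(\C)$. By exactness, there are $b_j\in A^{0,2+j}(\Kh_j)$, $1\le j\le4$, such that the total differential of $b=(b_j)$ is $\beta$. Thus $\partial_\vartheta b_1=\beta$ and $\partial_\vartheta b_{j+1}=\pm\overline\partial b_j$.

We can arrange that $\lambda:=[b_4]\in H^6(\Kh_4)\otimes\C$ is rational. Indeed, let $\mathcal Z\subset\Kh_3$ be the image of $\Kh_4$. Up to sign, the class of $\overline\partial b_3$ in $H^6(\mathcal Z)\otimes\C$ is the image of $\beta$ under three connecting homomorphisms, so it is rational. The map $H^6(\Kh_4)\to H^6(\mathcal Z)$ is surjective since $\dim\Ab=6$. Choose a rational preimage, and correct a representative by a $\overline\partial$-exact form.

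By Serre duality, $\lambda$ is a family of linear forms $\lambda_I:\mathcal M_{k_I}\to\Q$, $|I|=4$, and $\partial_\vartheta\lambda=0$. By 3.3 (i) and (ii),
\[
\kappa:=(\lambda_I(Z_I))_I\in\CH^3(C_4)\quad\text{satisfies}\quad\delta\kappa=0 .
\]

Now consider the maps
\[
\Theta_\ast:A^{0,p}(\Kh_j)\longrightarrow A^p(C_j\times[-1,1]),\qquad(\gamma_I)\longmapsto\Big(\int_\Ah\gamma_I\wedge\Theta_I\Big).
\]
By 3.3, they carry $\partial_\vartheta$ to $\delta$. By Stokes' formula, they carry $\overline\partial$ to $\pm d$. After inserting signs depending only on $p$ (none for $p=6$), they form a morphism of double complexes. So $c:=\Theta_\ast b$ has total differential $\Theta_\ast\beta$, which restricts to zero at $t=\pm1$.

The restrictions $c^\pm$ of $c$ to $t=\pm1$ are therefore cocycles. By 3.3 (iii), both $c_4^\pm$ represent $\kappa$. By 2.3~c), $c^+$ and $\overline{c^-}$ lie in $F^3$. By 3.7, the lift of $\kappa$ to $F^0\bH$ is
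\[
e_F=(2\pi i)^3[c^+],\qquad\text{and}\qquad\overline{e_F}=(2\pi i)^3[c^-],
\]
the conjugate being taken for the real structure of $\bH$. Integrating over $t$, the homotopy formula gives
\[
[c^+]-[c^-]=\pm[\rho_\beta],\qquad\rho_\beta:=\int_\Ah\beta\wedge\eta\in A^2(X).
\]

Hence $e_F-\overline{e_F}$ lies in $\bH_0\otimes\C$. So $\bH_\kappa/\bH_0$ splits as a real Hodge structure, and by 3.6 it splits in $\MM$. The preimage of the splitting is an extension of $\Q(0)$ by $\bH_0$, and it contains $e_F$. Its pushout along $\pr$ has regulator $\pm\frac12(2\pi i)^3\pr[\rho_\beta]$. Take this pushout or its negative for $\xi(\beta)$, and apply 4.2 and Fubini's theorem. \ende

\section{The Serre pairing of two theta lifts}

\pt{5.1} Let $\omega_j=p_j^+e_j^++p_j^-e_j^-$ be a non-zero invariant differential on $E_j$ over $\Q$, and $\Delta:=p_1^+p_1^-p_2^+p_2^-$. Put
\[
a_1:=\omega_1\otimes\omega_2,\qquad a_2:=\overline\omega_1\otimes\omega_2+\omega_1\otimes\overline\omega_2,\qquad\rho_j:=\rho(f^\ast a_j).
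\]

Let $G:=\SO(V)$. On $G(\R)$, take the Haar measure given by the hyperbolic measure on $\Hh_1^2$ and the probability measure on $\SO(2)\times\SO(2)$. At the finite places, give $\SO(M_2(\Z_p))$ volume one. On $V^3$ use the self-dual measures, and on $\Sp_6(\Aa)$ the Tamagawa measure.

Let $F_j$ be the newvector on $\operatorname{PGL}_2(\Aa)$ for which the pullback of $\omega_j$ is $iF_j\,dz/y$. Consider $F:=F_1\otimes F_2$ as a function on $[G]$. Integrating $f^\ast(a_1\wedge\overline a_1)$ gives
\[
\langle F,F\rangle\approx\Delta .
\]
For a Schwartz function $\Psi$ on $V(\Aa)^3$, let $\theta(\Psi,F)(g):=\int_{[G]}\theta(g,h;\Psi)F(h)\,dh$ be the theta lift to $\Sp_6$.

Let $\Sigma$ be the set of primes dividing $2N$. Let $\Sh$ be the space of $\Q$-valued Schwartz functions on $\prod_{p\in\Sigma}V(\Q_p)^3$, extended by the characteristic functions of $M_2(\Z_p)^3$ for $p\notin\Sigma$. We take $\phi\in\Sh$.

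We need two involutions of $V$; both act on $\Sh$. The first is the reflection $\iota$ which negates the scalars and fixes the matrices of trace zero. It conjugates $(g_1,g_2)$ into $(g_2,g_1)$. The second is $\sigma(x):=x\varepsilon$, where $\varepsilon=\operatorname{diag}(1,-1)$. It satisfies $Q\circ\sigma=-Q$, and conjugates $(g_1,g_2)$ into $(g_1,\varepsilon g_2\varepsilon)$.

Take $z_0=(i,i)$. Its negative plane has the basis $2^{-1/2}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $2^{-1/2}\varepsilon$. For the positive plane, use the image of this basis under $\sigma$. In the coordinates of 2.2, $\sigma$ interchanges $u$ and $v$, while $\iota$ changes the sign of $u_2$. Let $P_1,\dots,P_{10}$ be the coordinates of the $\Sym^3\C^3$-valued function
\[
(u_1\times u_2)\,v^+v^+\cdot G_0
\]
in the orthonormal basis of normalized monomials. Here $\times$ is the cross product. The $P_\nu$ are odd under $\iota$, and span an irreducible representation of $U(3)$. One of them is
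\[
P:=(u_{11}u_{22}-u_{12}u_{21})(v_{13}+iv_{23})^2\,G_0 .
\]

\pt{5.2} {\bf Lemma:} Lift $\rho_1$ and $\rho_2$ to $\Sp_6(\Aa)$. The coefficients of $\rho_1$ are linear combinations of the $\theta(P_\nu\phi,F)$, and those of $\rho_2$ are linear combinations of the $\overline{\theta(P_\nu\,\sigma\phi,F)}$. Moreover,
\[
\rho_1\wedge\rho_2\wedge d\tau\approx\pi^{-2}\sum_\nu\theta(P_\nu\phi,F)\,\overline{\theta(P_\nu\,\sigma\phi,F)}\ \frac{dR\,dY}{\det Y^4}.
\]

{\bf Proof:} Reversal of orientation induces complex conjugation on $Y_0(N)^2(\C)$, which interchanges the two terms of $f^\ast a_2$. By 2.3~d), $\rho_2=2\rho(f^\ast(\overline\omega_1\otimes\omega_2))$. The form $f^\ast(\overline\omega_1\otimes\omega_2)$ corresponds to $F':=\overline F_1\otimes F_2$.

We need the coefficients of $d\overline z_1\wedge d\overline z_2$ and of $dz_1\wedge d\overline z_2$ in $\int_{-1}^1\Phi$. At $z_0$, the $dz_j$ are $\Q(i)$-linear combinations of the entries of $\varpi^+$. They are eigenvectors, of opposite weights, for the rotations of the positive plane. In the expansion of $\exp(S)$, the last term of $S$ is used exactly once. It contributes the factor $\pi^{-1}$. The integrals over $t$ are those of $(1-t)^2$ and of $1-t^2$, which are non-zero rational numbers. Hence the two coefficients are $\approx\pi^{-1}\Psi_1G_0$ and $\approx\pi^{-1}\Psi_2G_0$, where
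\begin{align*}
\Psi_1&=\sum\sgn(abc)\,\big(dY(\hat u_1\times\hat u_2)\big)_a\wedge(dY\hat v^+)_b\wedge(dY\hat v^+)_c,\\
\Psi_2&=\sum\sgn(abc)\sgn(a'b'c')\;y_a\,y_{a'}\,(dY\hat v^+)_b\wedge dY_{cc'}\wedge(dY\hat v^-)_{b'} .
\end{align*}
The sums run over permutations of $(123)$, and $y$ is one of $\hat u_1\pm i\hat u_2$.

These expressions are equivariant under $\SL_3$. Let $W$ be the representation in which $\hat v^\pm$ and $\hat u_1\times\hat u_2$ take their values; then $y$ belongs to $W^\vee$. The space of $3$-forms in the $dY_{ij}$ is isomorphic to $\Sym^3W\oplus\Sym^3W^\vee$. The expression $\Psi_1$ is symmetric in its three vector arguments, so it factors through $\Sym^3W$. The constituents of $\Sym^2W^\vee\otimes W\otimes W$ have dimensions $27,10,8,8,1$. So $\Psi_2$ factors through $(\hat v^+\times\hat v^-)\,yy\in\Sym^3W^\vee$.

Consequently, the wedge product of $\Psi_1$ and $\Psi_2$, in independent variables, is a rational multiple of the natural pairing of these two cubic tensors. To see that the multiple is non-zero, let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis. With all three arguments equal to $\epsilon_3$, we get $\Psi_1=6\,dY_{13}\wedge dY_{23}\wedge dY_{33}$. With $(\hat v^+,\hat v^-,y)=(\epsilon_1,\epsilon_2,\epsilon_3)$, we get $\Psi_2=-3\,dY_{11}\wedge dY_{12}\wedge dY_{22}$.

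The coordinates of both cubic tensors are harmonic polynomials. When they are applied to $G_0$, the hats can therefore be dropped at the cost of a factor $2^4$. We obtain the lemma with $\theta(P'_\nu\phi,F')$ in place of $\overline{\theta(P_\nu\,\sigma\phi,F)}$, where the $P'_\nu$ are the coordinates of $(v_1\times v_2)\,yy\cdot G_0$.

Finally, $Q\circ\sigma=-Q$ implies
\[
\overline{\theta(g,h;\Psi)}=\theta(g,\sigma h\sigma;\overline{\Psi\circ\sigma}).
\]
Since $F_2$ has real Fourier coefficients, $F_2(\varepsilon g\varepsilon)=\overline{F_2(g)}$. Hence $\overline{F'(\sigma h\sigma)}=F(h)$. The function $\overline{P'_\nu\circ\sigma}$ is either $P_\nu$ or $\overline{P_\nu}$. By 2.3~a), the weights of $P_\nu$ and $P'_\nu$ under $\SO(2)\times\SO(2)$ are opposite to those of $F$ and $F'$ respectively. So it is $P_\nu$. \ende

\pt{5.3} Fourier analysis on $\Aa^\ast/\Q^\ast\Aa^{\ast2}$ shows that for cusp forms $A_j,A'_j$ on $\operatorname{PGL}_2$, the product $\langle A_1\otimes A_2,A_1'\otimes A_2'\rangle$ on $[G]$ is a fixed multiple of
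\[
\sum_\psi\langle A_1\otimes\psi,A_1'\rangle\,\langle A_2\otimes\psi,A_2'\rangle,
\]
where $\psi$ runs through the characters with $\psi^2=1$. In cases (S) and (R), $F_1$ and $F_2$ have no common non-trivial self-twist. Therefore
\[
\langle hF,F\rangle=\langle F,F\rangle\prod_vm_v(h_v),
\]
where $m_v$ is the product of the two local matrix coefficients of $F_1$ and $F_2$, normalized by $m_v(1)=1$. In case (R), $F_1$ is not a twist of $F_2$, so all translates of $F_2\otimes F_1$ are orthogonal to $F$. Define
\[
Z_v(\Psi,\Psi'):=\int_{G(\Q_v)}\langle h\Psi,\Psi'\rangle\,m_v(h)\,dh,\qquad Z_\Sigma:=\bigotimes_{p\in\Sigma}Z_p .
\]
These are local doubling integrals at $s=3/2$. They converge absolutely, since the local representations are tempered \cite{Y}. Put $\phi^\flat:=\phi-\iota\phi$ in case (S), and $\phi^\flat:=\phi$ in case (R).

{\bf Proposition:} For $\phi,\phi'\in\Sh$, the $\theta(P_\nu\phi,F)$ are cusp forms. The form $\mathbf h(\phi,\phi'):=\langle\theta(P\phi,F),\theta(P\phi',F)\rangle$ satisfies
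\[
\mathbf h(\phi,\phi')\approx\frac{L(E_1\times E_2,3)}{\zeta(4)\zeta(6)}\cdot\Delta\cdot Z_\infty(P,P)\cdot Z_\Sigma(\phi^\flat,\phi').
\]

{\bf Proof:} We pass to $\Or(V)$. Let $K^\Sigma:=\prod_{p\notin\Sigma}\Or(M_2(\Z_p))$. Extend $F$ to a function $\tilde F$ on $\Or(V)(\Q)\,G(\Aa)\,K^\Sigma$ by left and right invariance, and then by zero to a cusp form on $[\Or(V)]$. Up to powers of two, $\tilde F$ and $F$ have the same theta lifts and the same norm. Since $P_\nu$ is odd under $\iota$, the lifts only depend on the part $\tilde F^-$ of $\tilde F$ which is odd under $\iota\in\Or(V)(\R)$.

The module generated by $\tilde F^-$ is a finite sum of irreducible cuspidal representations $\Pi$. There are two irreducible representations $\Pi^\pm$ of $\Or(2,2)$ containing the discrete series of weight $(2,2)$. They are distinguished by the sign of $\iota$ on the lowest weight vector, and $\Pi^-=\Pi^+\otimes\det$. Each of our $\Pi$ has real component $\Pi^-$.

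The representation $\Pi^+$ occurs in the theta correspondence with $\SL_2(\R)$. This is Shimizu's correspondence in weight two, the lowest weight being realized by the $\iota$-invariant function $(v^+)^2G_0$ on $V(\R)$. By the conservation relation \cite{SZ}, the genera in which $\Pi^+$ and $\Pi^+\otimes\det$ first occur add up to $\dim V=4$. So $\Pi^-$ does not occur in genus $\le2$.

Hence the global lifts of $\Pi$ to genus $\le2$ vanish, and its lift to $\Sp_6$ is cuspidal. The Rallis inner product formula (\cite{GQT}, with $n=4$, $m=6$, $r=3$, $\epsilon_0=-1$) applies. For $A,A'\in\Pi$, and data unramified outside $\Sigma$, it reads
\[
\langle\theta(\Psi,A),\theta(\Psi',A')\rangle=\frac{L^\Sigma(2,\Pi)}{\zeta^\Sigma(4)\zeta^\Sigma(6)}\int_{\Or(V)(\Q_{\Sigma\cup\infty})}\langle h\Psi,\Psi'\rangle\langle hA,A'\rangle\,dh .
\]
The standard $L$-value $L^\Sigma(2,\Pi)$ equals $L^\Sigma(E_1\times E_2,3)$ for all our $\Pi$. The formula extends to their sum. For isomorphic summands, this follows by polarization. For non-isomorphic ones, both sides vanish, the left one by Howe duality (\cite{Ho}, \cite{GT}). So it holds for $A=A'=\tilde F^-$. For $\Psi=P\phi$ and $\Psi'=P\phi'$, we may then replace $\tilde F^-$ by $\tilde F$ on both sides.

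The function $\langle h\tilde F,\tilde F\rangle$ is supported on $G(\Q_{\Sigma\cup\infty})$ and its translate by the diagonally embedded $\iota$. This element carries $\tilde F$ to the extension of $F_2\otimes F_1$, and $P\phi$ to $-P\,\iota\phi$. So the second coset contributes the term $-\iota\phi$ in case (S), and nothing in case (R). The omitted Euler factors are non-zero rational numbers. \ende

\pt{5.4} By 5.2 and 5.3, the forms $\rho_1,\rho_2$ are cuspidal. By 4.1, they define classes in $H\otimes\C$.

{\bf Corollary:} $B(\rho_1,\rho_2)\approx\pi^4\,\mathbf h(\phi,\sigma\phi)$.

{\bf Proof:} By 3.1, $B(\rho_1,\rho_2)=\pm\int_{\Ah(\C)}\rho_1\wedge\rho_2\wedge d\tau$. By Siegel's formula, the volume of $\Ah(\C)$ for $dR\,dY/\det Y^4$ is a rational multiple of $\prod_{k=1}^3\pi^{-k}\zeta(2k)$, hence of $\pi^6$. The Tamagawa number of $\Sp_6$ is one. Now integrate 5.2. By Schur's lemma for $U(3)$, the ten terms have the same integral. \ende

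\section{The local integrals}

\pt{6.1} {\bf Lemma:} $Z_\infty(P,P)=\frac45\pi^2\langle P,P\rangle\approx\pi^{-2}$.

{\bf Proof:} $m_\infty$ vanishes off the identity component. On that component, the integrand is bi-invariant under $\SO(2)\times\SO(2)$. Let $h=(h_1,h_2)$ with $h_j=\operatorname{diag}(e^{r_j/2},e^{-r_j/2})$, $r_j\ge0$. It acts on the planes $(u_1,v_1)$ and $(u_2,v_2)$ by hyperbolic rotations with parameters $t_1=(r_1+r_2)/2$ and $t_2=(r_1-r_2)/2$. With $c_j:=\cosh t_j$, we have
\[
m_\infty(h)=\cosh^{-2}(r_1/2)\cosh^{-2}(r_2/2)=4(c_1+c_2)^{-2}.
\]
The measure is
\[
4\pi^2\sinh r_1\sinh r_2\,dr_1dr_2=8\pi^2(c_1^2-c_2^2)\,dt_1dt_2,\qquad|t_2|\le t_1 .
\]

On a single plane with scalar coordinates $(u,v)$, a hyperbolic rotation preserves $\deg_{\hat u}-\deg_{\hat v}$. A Gaussian integral shows that the normalized diagonal matrix coefficient of $\hat u^nG_0$, and of $\hat v^nG_0$, is $\cosh^{-n-1}t$. So the first two vectors of $x\in V^3$, which carry the factor $u_{11}u_{22}-u_{12}u_{21}$, contribute $(c_1c_2)^{-3}$. The third vector carries $\hat v_{13}^2-\hat v_{23}^2+2i\hat v_{13}\hat v_{23}$, whose terms have squared norms in the ratio $1:1:2$. It contributes $\frac14(c_1c_2)^{-1}(c_1^{-1}+c_2^{-1})^2$. Altogether,
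\[
\langle hP,P\rangle\,m_\infty(h)=(c_1c_2)^{-6}\langle P,P\rangle .
\]
Substituting $y_j=\tanh t_j$, we find
\[
\frac{Z_\infty(P,P)}{\langle P,P\rangle}=8\pi^2\int_{|y_2|\le y_1\le1}(y_1^2-y_2^2)(1-y_1^2)(1-y_2^2)\,dy_1dy_2=\frac{8\pi^2}{10}.
\]
Finally, $\langle P,P\rangle$ is a moment of degree eight of $e^{-2\pi|x|^2}$ on $\R^{12}$, so it lies in $\Q^\ast\pi^{-4}$. \ende

\pt{6.2} {\bf Lemma:} $Z_\Sigma$ is $\Q$-valued on $\Sh$, and $Z_\Sigma(\phi^\flat,\phi)\ne0$ for some $\phi\in\Sh$.

{\bf Proof:} A normalized matrix coefficient of a newvector is the eigenvalue of a double coset operator, divided by its degree. Since $F_1$ and $F_2$ belong to elliptic curves over $\Q$, $m_p$ is $\Q$-valued. So is $\langle h\phi_p,\phi_p'\rangle$. Hence the doubling integral for the standard section through $\phi_p\otimes\phi'_p$ is a power series in $p^{3/2-s}$ with rational coefficients. It represents a rational function \cite{LR}, which is then defined over $\Q$. Its value at $s=3/2$ is $Z_p(\phi_p,\phi'_p)$.

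For the second claim, let $x_0\in V^3$ be a basis of the matrices of trace zero. For $T$ in a small compact open neighbourhood $O$ of its Gram matrix, choose analytically a triple $x(T)$ of matrices of trace zero with Gram matrix $T$. The group $G(\Q_p)$ acts simply transitively on the triples with a given non-degenerate Gram matrix. So $(h,T)\mapsto h\,x(T)$ is an open embedding of $G(\Q_p)\times O$ into $V(\Q_p)^3$.

For a $\Q$-valued test function $\psi$ on $G(\Q_p)$, put $\phi_p(h\,x(T)):=\psi(h)$, and extend by zero. Then $Z_p(\phi_p,\phi_p)$ is a positive multiple of
\[
\Big\|\int\psi(h)\,h^{-1}F\,dh\Big\|^2 .
\]
Since $\iota$ fixes $x(T)$, the function $\iota\phi_p$ corresponds to $\psi^\iota(h):=\psi(\iota h\iota)$.

Take for $\psi$ the characteristic function of a small compact open subgroup normalized by $\iota$. Then $\iota\phi_p=\phi_p$ and $Z_p(\phi_p,\phi_p)>0$. This settles case (R). In case (S), change the choice at one prime $p\in\Sigma$. Pick $g\in\SL_2(\Q_p)$ such that $gF_1$ is not proportional to $F_1$. Let $\psi_0$ be the characteristic function of a small neighbourhood of $(g^{-1},1)$, and take $\psi=\psi_0-\psi_0^\iota$. The vector above becomes a non-zero multiple of $gF_1\otimes F_1-F_1\otimes gF_1\ne0$, and $\phi^\flat=2\phi$. \ende

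\section{Proof of Theorem 1.3}

\pt{7.1} The form $\mathbf h$ on $\Sh$ is positive semi-definite. By 5.3, 6.1 and 6.2, it is non-zero. The two eigenspaces of $\sigma$ span $\Sh$. So by the Cauchy--Schwarz inequality, there is $\phi\in\Sh$ with $\sigma\phi=\pm\phi$ and $\mathbf h(\phi,\phi)\ne0$. Perform the constructions of sections 3 and 4 with this $\phi$. Then 5.3, 5.4, 6.1 and 6.2 give
\[
B(\rho_1,\rho_2)\approx\pi^4\cdot\pi^{-10}\cdot\pi^{-2}\cdot\Delta\,L(E_1\times E_2,3)=\pi^{-8}\Delta\,L(E_1\times E_2,3).
\]

\pt{7.2} Choose $\beta_j,\beta'_j\in H$ which form a symplectic basis modulo the radical of $B$. For any $\gamma,\gamma'\in H\otimes\C$,
\[
B(\gamma,\gamma')=\sum_j\big(B(\beta_j,\gamma)B(\beta_j',\gamma')-B(\beta'_j,\gamma)B(\beta_j,\gamma')\big).
\]
Put $\xi_j:=\xi(\beta_j)$ and $\xi_j':=\xi(\beta'_j)$, and define $\mathcal R\in\R$ by $\sum_jr(\xi_j)\wedge r(\xi'_j)=\mathcal R\cdot\mathbf e$. Theorem 4.3 says that
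\[
\langle r(\xi(\beta)),a_k\rangle=\tfrac12(2\pi i)^3B(\beta,\rho_k),\qquad k=1,2 .
\]
Taking $\gamma=\rho_1$ and $\gamma'=\rho_2$, we get
\[
\mathcal R\cdot(2\pi i)^4\det\begin{pmatrix}\langle e^+,a_1\rangle&\langle e^+,a_2\rangle\\ \langle e^-,a_1\rangle&\langle e^-,a_2\rangle\end{pmatrix}=\tfrac14(2\pi i)^6B(\rho_1,\rho_2).
\]
We have $\overline\omega_j=p_j^+e_j^+-p_j^-e_j^-$. So up to a common rational factor, the rows of the matrix are $p_1^-p_2^-(1,-2)$ and $p_1^+p_2^+(1,2)$. Its determinant lies in $\Q^\ast\Delta$. With 7.1,
\[
\mathcal R\approx\pi^{-6}L(E_1\times E_2,3).
\]
Both sides are real and non-zero, so their ratio lies in $\Q^\ast$. In case (S), $L(E\times E,3)$ equals $\zeta(2)L(\Sym^2E,3)$. Hence in both cases, $\mathcal R\in\Q^\ast\cdot\pi^{2-2d}L(M,3)$. Multiplying the $\xi_j$ by a rational number completes the proof. \ende

\end{document}
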